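\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cDS}{\mathcal D^\cS}
\newcommand{\cX}{\mathcal X}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\Split}{\mathrm{Split}}

\title{Finite initial segments in Scott sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cS$ be a Scott set and let $\cDS$ be the partial order of the Turing degrees of its members. We show that every finite lattice is isomorphic to an initial segment of $\cDS$. Hence $\cDS$ and the full structure $\cD$ of Turing degrees satisfy exactly the same $\forall\exists$ sentences in the language of partial orders. This answers a question of Ku\v{c}era and Slaman, one half of which was settled by Westrick.
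\end{abstract}

\maketitle

Ku\v{c}era and Slaman \cite{ks} asked whether, for every Scott set $\cS$, the partial order $\cDS$ of degrees of members of $\cS$ has the same $\forall\exists$ theory as $\cD$. They obtained agreement on sentences with one variable of each kind, using their incomparability theorem and the theorem of Groszek and Slaman \cite{gs} that every Scott set contains a set of minimal degree. Westrick \cite{westrick} proved that every $\forall\exists$ sentence true in $\cD$ is true in $\cDS$, and left the converse open. We prove the converse (Corollary \ref{cor:main}).

The decision procedure of Lerman \cite{lerman} and Shore \cite{shore} for the $\forall\exists$ theory of $\cD$ has two ingredients. One is an extension of embeddings theorem, which Westrick carried over to Scott sets. The other is Lerman's theorem \cite{lerman71} that every finite lattice is an initial segment of $\cD$. Theorem \ref{thm:main} carries this over as well. The Groszek--Slaman theorem is the case of the two-element lattice, and we know of no earlier result on a larger lattice that covers all Scott sets.

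As in \cite{gs}, we build a $\Pi^0_1$ class each of whose members $Y$ either is the desired set or supplies permissions for a second construction. Here the permissions, called windows, are only available relative to a set computed by $Y$. The second construction therefore branches on guesses about that set, and another use of compactness selects a branch. It draws on the full approximation method of Yates \cite{yates} and on Lerman's partial trees \cite[Chapter XII]{lerman}. Coding one of boundedly many guesses into a splitting tree is an idea of Ishmukhametov \cite{ish}.

We also need a representation of finite lattices by equivalence relations (Lemma \ref{lem:rep}), which strengthens the theorem of Pudl\'ak and T\r{u}ma \cite{pt}. Its proof is a finite version of J\'onsson's free construction \cite{jonsson}, in the spirit of the finite covers of \cite{bgo}. We use a sequence of finite sets because a finite lattice need not be the congruence lattice of a finite algebra \cite{flrp}.

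Fix a finite lattice $L$ with $0\ne1$. A \emph{space} is a set with a symmetric $L$-valued \emph{agreement} function $d$ such that $d(\alpha,\beta)=1$ iff $\alpha=\beta$, and $d(\alpha,\gamma)\ge d(\alpha,\beta)\wedge d(\beta,\gamma)$. Write $\alpha\equiv_x\beta$ if $x\le d(\alpha,\beta)$. A \emph{homomorphism} is a map preserving every $\equiv_x$, and an \emph{isometric} map is one preserving $d$. On products, and so on strings of equal length, $d$ is the meet over all coordinates. A \emph{link} of a pair $\alpha,\beta\in A$ is its image, as an unordered pair, under a homomorphism defined on $A$.

\begin{lem}\label{lem:rep}
There is a computable sequence of finite spaces $A_0\subseteq A_1\subseteq\cdots$, with points $p^z_j,q^z_j\in A_j$ of agreement $z$ for $j\ge1$ and $z\in L$, such that:
\begin{enumerate}
\item[(a)] for each $\alpha\in A_j$ and $z\in L$ there is $\beta\in A_j$ with $d(\alpha,\beta)=z$;
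\item[(b)] if $1\le j<k$ and $u\equiv_z v$ in $A_k$, some homomorphism $A_j\to A_k$ sends $(p^z_j,q^z_j)$ to $(u,v)$;
\item[(c)] if $\alpha,\beta\in A_{j-1}$ have agreement $z$, a chain of their links in $A_j$ joins $p^z_j$ to $q^z_j$.
\end{enumerate}
Moreover $A_0$ is the product, over all $z<1$, of a two-point space of agreement $z$.
\end{lem}

\begin{proof}
A \emph{cell} on a space $A$ is a map $c:A\to L$ with $c(\gamma)\wedge d(\gamma,\gamma')=c(\gamma')\wedge d(\gamma,\gamma')$ for all $\gamma,\gamma'$. Constants and the maps $w\wedge d(\cdot,\delta)$ are cells. A function from a finite set to $L$ is \emph{balanced} if it takes all values equally often. A family of cells $(c_i)$ is balanced if $i\mapsto c_i(\gamma)$ is balanced for every $\gamma$.

Every finite family of cells on a finite space extends to a balanced one of size $r|L|$, for all large $r$. Indeed, the number $n_w(\gamma)$ of cells with $c(\gamma)\ge w$ is constant on $\equiv_w$-classes. Adding $w\wedge d(\cdot,\delta)$ raises $n_w$ by one on the class of $\delta$ only, and changes $n_{w'}$ only for $w'\le w$. Working down from the top of $L$, we make every $n_w$ constant. The number of cells with any given value is then independent of $\gamma$, and we finish by adding constants.

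Suppose $A_0,\dots,A_{j-1}$ are given, and put $r_0=1$. Choose a multiple $r_j$ of $r_{j-1}$ and a balanced family $\mathcal C$ of $r_j|L|$ cells on $A_{j-1}$ that includes all constants and all $w\wedge d(\cdot,\delta)$. Let $J$ be a set of that size. For each tuple $(\tau_z)_{z\in L}$ of balanced functions on $J$ with $\tau_z\wedge z=\tau_1\wedge z$, take a copy of $J$, called a \emph{block}. The union $I_j$ of the blocks is the set of \emph{registers}, and the tuples define functions $\tau_z:I_j\to L$.

By \cite{erdos} there is a finite tournament $K_0$ in which any $2|L|$ vertices are beaten by a common vertex. Let $K_j$ be the lexicographic product $K_0[K_{j-1}]$, and call its vertices \emph{colors}. If $j<k$, any $2|L|$ colors in $K_k$ are beaten by all members of some copy of $K_j$.

A \emph{state} $p$ consists of a type $\tau_p:I_j\to L$, a tag $t_p(w)$ for each $w\in L$, and a content for each register $i$ with $\tau_p(i)\ne1$. Register $i$ is \emph{visible at $w$} if $w\not\le\tau_p(i)$. Thus it is visible at $w_1\vee w_2$ iff it is visible at $w_1$ or at $w_2$. The \emph{label} of $p$ at $w$ consists of $t_p(w)$ and the registers visible at $w$, with their contents. Put $p\equiv_w q$ if the labels agree at all $w'\le w$. This implies $\tau_p\wedge w=\tau_q\wedge w$.

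The \emph{initial state} $o_z$ has type $\tau_z$. It has the colorless tag $1$ at each $w\le z$, and the colorless tag $z$ elsewhere. Its contents are $*_1$ in the registers visible at $z$, and $*_z$ in the others. For $z\ne z'$ we have $o_z\equiv_w o_{z'}$ iff $w\le z\wedge z'$. Put $p_j^z=o_1$ and $q_j^z=o_z$.

A \emph{move} $\mu$ consists of a color $\kappa$, a space $A$ among $A_0,\dots,A_{j-1}$, a point $\alpha\in A$, and a family $(c_i)_{i\in I_j}$ of cells on $A$ which, on each block, is balanced and includes $d(\cdot,\alpha)$. It applies to $p$ if $c_i(\alpha)=\tau_p(i)$ for all $i$ and $\kappa$ beats every color occurring among the tags of $p$. It then yields a state $p^\gamma$ of type $i\mapsto c_i(\gamma)$ for each $\gamma\in A$. Contents are copied from $p$, and registers that were empty in $p$ receive the function $t_p$. The tag of $p^\gamma$ at $w$ is $t_p(w)$ if $w\le d(\gamma,\alpha)$. Otherwise it is $(\mu,[\gamma]_{\equiv_w})$, which has color $\kappa$, and we call $w$ \emph{fresh}. The definition of a cell gives $p^\alpha=p$, and $p^\gamma\equiv_w p^{\gamma'}$ iff $\gamma\equiv_w\gamma'$. Let $A_j$ be the closure of the initial states under moves. There are finitely many possible tags and contents, so $A_j$ is finite.

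To see that $A_j$ is a space, suppose $p\equiv_{w_1}q$ and $p\equiv_{w_2}q$, and let $w=w_1\vee w_2$. We show $p\equiv_w q$. Tracing $p$ back through its moves, we may replace it by a $\equiv_w$-equivalent state that is initial or has $w$ fresh, and likewise for $q$. If both are initial we are done. Otherwise say $p=\bar p^{\gamma}$, by a move of color $\kappa$. One of $w_1,w_2$ is fresh, so $\kappa$ occurs at these two places, and any other color there is beaten by $\kappa$. Hence $q=\bar q^{\gamma'}$ is not initial, and by symmetry its move also has color $\kappa$. The same $w_i$ are therefore fresh in $p$ and $q$, and their tags show that the moves are equal.

For each $i$ we have $\gamma\equiv_{w_i}\gamma'$, either by the fresh tags or because both points are $\equiv_{w_i}\alpha$. So $\gamma\equiv_w\gamma'$. A register with cell $d(\cdot,\alpha)$ is visible at a fresh $w_i$, so $t_{\bar p}=t_{\bar q}$. Thus $p$ and $q$ have the same tags at all $w'\le w$. Every register visible at $w$ is visible at $w_1$ or $w_2$, so $p\equiv_w q$.

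All types are balanced on each block, so $\mathcal C$ provides a move at any $p\in A_j$ with any $\alpha\in A_{j-1}$. Thus $A_j$ contains an isometric copy of $A_{j-1}$ through each of its points. We identify $A_{j-1}$ with one such copy, and (a) follows by induction.

For (b), regard the registers $i$ in a block of $I_k$ as edges $(\tau_u(i),\tau_v(i))$ of an $r_k$-regular bipartite multigraph. By K\H{o}nig's theorem it is a union of disjoint perfect matchings. So the block splits into sets of size $r_j|L|$ on which $\tau_u$ and $\tau_v$ are both balanced. Hence there is $f:I_k\to I_j$, mapping each such set bijectively onto a block, with $\tau_z\circ f=\tau_v$ and $\tau_{z'}\circ f=\tau_u$ for $z'\ne z$. Embed $K_j$ into the colors that beat all colors of $u$ and $v$.

Translate a move of $A_j$ into a move of $A_k$ by mapping its color and using the cells $c_{f(i)}$. This also translates colored tags. Translate the colorless tag $z$ at $w$ to $t_v(w)$, and the other colorless tags to $t_u(w)$. Finally translate a state by letting register $i$ copy register $f(i)$. Here $*_z$ becomes the content of $i$ in $v$, the other stars become its content in $u$, and stored tags are translated. Then $o_z$ goes to $v$, the other initial states go to $u$, and translation commutes with moves. So it maps $A_j$ into $A_k$. It acts label by label, so it is a homomorphism.

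For (c), each \emph{step} $p\mapsto p^\beta$ using $\mathcal C$ and $\alpha$ is a link, and preserves the $\equiv_z$-class. By balance there is a permutation $\pi$ of $\mathcal C$ with $(\pi c)(\alpha)=c(\beta)$. Give each register a cell $c$ at the first step, $\pi c$ at the second, and so on. After a number of steps equal to the order of $\pi$, the type is restored.

Now take two registers in one block, of types $w$ and $w\wedge z\neq w$. Start them with the cells $w\wedge d(\cdot,\alpha)$ and the constant $w\wedge z$. After one step both have type $w\wedge z$, so we may exchange their cells for the remaining steps. The net effect is to exchange their types and change no others. By composing such exchanges we can reach any type that is balanced on each block and has the same meet with $z$.

So take $o_z$ to a state of type $\tau_1$. Then apply the same steps to this state and to $o_1$, with colors beating the colors of both. After one step the two states have the same tags. A register in which they differ is invisible at $z$, so we can bring it to type $1$. From then on it is empty in both states or has the same content in both. After treating all such registers, the two states coincide.
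\end{proof}

We use two consequences of (b) and (c).
\begin{enumerate}
\item[(d)] For $j\ge2$, any two $\equiv_{x\wedge y}$-equivalent points of $A_j$ are joined by a chain of $\equiv_x$ and $\equiv_y$ steps, of length bounded independently of $j$.
\item[(e)] If $\alpha,\beta\in A_i$ have agreement $w$ and $j\ge i+2$, any two $\equiv_w$-equivalent points of $A_j$ are joined by a chain of links of $\alpha,\beta$.
\end{enumerate}
For (d), note that $A_0$ contains points $\alpha\equiv_x\gamma\equiv_y\beta$ with $d(\alpha,\beta)=x\wedge y$.

Let $\Theta=\bigcup_jA_j$, coded in $\omega$. For a finite or infinite sequence $\sigma$ from $\Theta$, obtain $\sigma_x$ by replacing each letter with the least $\equiv_x$-equivalent letter. Then $X_x\le_TX_y$ whenever $x\le y$. Call $X\in\Theta^\omega$ \emph{good} if $x\mapsto\deg X_x$ is an isomorphism from $L$ onto the degrees below $X$.

A \emph{functional of type $x$} is a Turing functional that is given $\sigma_x$ as its oracle. List the functionals of all types as $\Psi_0,\Psi_1,\dots$. We write $\Psi^\sigma_s$ for the string output in $s$ steps, and $\Psi^\sigma=\Psi^\sigma_{|\sigma|}$. This string depends only on $\sigma\uh s$ and grows by at most one symbol per step.

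We now build the $\Pi^0_1$ class. Let $N_j=A_0\times\dots\times A_{j-1}$. A \emph{tree} $T$ is a sequence of isometric maps $T_j:N_j\to\Theta^{\ell_j}$ such that $T_{j+1}(\rho,\alpha)$ properly extends $T_j(\rho)$. Its set of paths $[T]$ is an isometric copy of $\prod_jA_j$. It is \emph{plain above $j$} if $T_{i+1}(\rho,\alpha)=T_i(\rho)\alpha$ for all $i\ge j$. At stage $s$ we have a tree $T^s$ that is plain above $s$, starting with the identity.

Fix a computable sequence $1=k_0<k_1<\cdots$ with $k_{n+1}-k_n>(n+1)|L||N_{k_n}|$. An \emph{$n$-node} is an element $\rho$ of $N_{k_n}$, and $\rho[s]=T^s_{k_n}(\rho)$. The $n$-node of $Y\in[T^s]$ is the one with $\rho[s]\prec Y$. An \emph{$n$-restriction} at stage $s$ is a map
$$R(\rho)=T^s_s(\rho,g(\rho)),$$
where $g:N_{k_n}\to A_{k_n}\times\dots\times A_{s-1}$ is a homomorphism. If $g$ is constant and some $R(\rho)\prec Y$, it is the restriction \emph{along $Y$}. To \emph{perform} $R$ is to replace $T_{k_n}$ by $R$ and make the tree plain above $k_n$.

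Level $n$ has the following possible actions at stage $s$, where $\Psi$ is among $\Psi_0,\dots,\Psi_n$ and has type $x$.
\begin{enumerate}
\item If $\Psi_s^{\rho[s]}$ and $\Psi_s^{\rho'[s]}$ are compatible, but $\Psi_s^{R(\rho)}$ and $\Psi_s^{R(\rho')}$ are not for some $n$-restriction $R$, perform $R$.
\item If $y\not\le x$ and $\Psi_s^{\rho[s]}$ is compatible with $\rho[s]_y$, but $\Psi_s^{R(\rho)}$ is incompatible with $R(\rho)_y$ for some $n$-restriction $R$, perform $R$.
\item Suppose $z<x$ and the $\equiv_x$-class of the $n$-node $\rho$ has no $(\Psi,z)$-\emph{guard}. Let $j$ be the least unused index with $k_n<j<k_{n+1}$. Suppose some $\nu\in N_{j+1}$ extends $\rho$, and there are $u\equiv_z v$ such that $\Psi_s$ gives different values at an argument $m$ on $T^s_s(\nu,u)$ and $T^s_s(\nu,v)$. By Lemma \ref{lem:rep}(b), applied coordinatewise, choose a homomorphism $h$ on $A_j$ sending $(p^z_j,q^z_j)$ to $(u,v)$. Redefine
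$$T_{j+1}(\mu,\alpha)=T^s_s(\mu,\nu(j),h(\alpha))\,\alpha,$$
and make the tree plain above $j+1$. The class of $\rho$ now has a $(\Psi,z)$-guard with argument $m$, and $j$ is used.
\item Carry out a \emph{service} of level $n$, which includes performing an $n$-restriction. Services are defined after Lemma \ref{lem:nowindows}. Their total number will be bounded by some $b_n$ known in advance.
\end{enumerate}
At stage $s$, the least level $n$ with $k_{n+1}\le s$ that can act takes one action. An $n$-restriction, or any action of a lower level, cancels the guards of level $n$ and frees their indices.

Between actions of lower levels, the strings $\rho[s]$ only grow, so each instance of (1) and (2) is used at most once. Hence levels $\le n$ act at most $a_n$ times in all, where $a_n$ is computed from $n$, $a_{n-1}$ and $b_n$. Since the $A_j$ increase, $[T^{s+1}]\subseteq[T^s]$. So $P=\bigcap_s[T^s]$ is a nonempty, computably bounded $\Pi^0_1$ class.

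Let $\lambda_n$ be the final length of the strings $\rho[s]$ for $n$-nodes $\rho$. An $n$-restriction or a lower action at stage $s$ makes their length at least $s$. So at stages $s>\lambda_n$ these strings are final and no guard of level $n$ is cancelled. Also, if $t\le s$ and no level below $n$ acts from stage $t$ on, then any $n$-restriction at stage $s$ \emph{truncates} to an $n$-restriction at stage $t$.

Let $Y\in P$ and let $\Xi$ be a functional with $Z=\Xi^Y$ total. An \emph{$n$-window for $m$} at stage $s$ is an $n$-restriction $R$ such that $Z\uh m$ is one of the strings $\Xi_s^{R(\rho)}$ and none of them properly extends it. Say that $Y$ \emph{has windows for $\Xi$} if, for every $n$ and every $Z$-computable $g$, infinitely many $m$ have an $n$-window at some stage $s\ge g(m)$.

An $(n+1)$-window yields an $n$-window, by fixing the intermediate letters. So if $Y$ does not have windows for $\Xi$, then for every large $n$ there is an increasing $Z$-computable $g$ such that no large $m$ has an $n$-window at a stage $\ge g(m)$.

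\begin{lem}\label{lem:nowindows}
If $Y\in P$ has windows for no functional, then $Y$ is good.
\end{lem}

\begin{proof}
Suppose $\Psi^Y=Y_y$, where $\Psi$ has type $x$ and $y\not\le x$. Take $n$ large and then a late stage $s$. In the preimage of $Y$ under $T^s$, replace letter $k_n$ by one having agreement $x$ with it. The resulting path is $\equiv_xY$, but differs from $Y$ modulo $y$ below $\lambda_{n+1}$. The restriction along this path makes action (2) possible, a contradiction. So $Y_y\le_TY_x$ iff $y\le x$.

Now let $Z\le_TY$. Choose $x$ minimal with $Z\le_TY_x$, and write $Z=\Psi^Y$ with $\Psi$ of type $x$. We must show $Y_x\le_TZ$, and may assume $x\ne0$. We consider only levels $n$ at least the index of $\Psi$.

\emph{Step 1: the $n$-node of $Y$ has a permanent $(\Psi,z)$-guard for each $z<x$.} Suppose not, and let $\sigma=Y\uh\lambda_{n+1}$. A \emph{witness for $m$} at stage $s$ is a path $Y'\in[T^s]$ with $\sigma\prec Y'$, $Y'\equiv_zY$ and $\Psi_s^{Y'}(m)$ defined. At late stages all witnesses for $m$ give the same value, since (3) is impossible.

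Let $\Xi$ be the functional which, on oracles $Y'$ extending $\sigma$, outputs $Y'_z(m)$ after $\Psi^{Y'}(m)$ has converged. Then $\Xi^Y=Y_z$. Fix $n'>n$ and $g$ showing that $Y$ does not have windows for $\Xi$. Suppose $m$ is large and some witness at a stage $\ge g(m)$ gives a value other than $Z(m)$. Since $Y$ is eventually a witness, there is a last stage $t$ with a wrong witness.

Let $R$ be the $n'$-restriction along $Y$ at stage $t+1$, truncated to stage $t$. Suppose $\rho$ is $\equiv_z$-equivalent to the $n'$-node of $Y$ and $\sigma\preceq R(\rho)$. Then $R(\rho)$ extends to a path in $[T^{t+1}]$ that is $\equiv_zY$. This path is not a witness at stage $t$, or it would still be a wrong witness at stage $t+1$. So $\Xi_t^{R(\rho)}\preceq Y_z\uh m$. For every other $\rho$, the string $\Xi_t^{R(\rho)}$ does not extend $Y_z\uh\lambda_{n'}$. Hence $R$ is an $n'$-window for some $m'$ with $|\Xi^Y_t|\le m'\le m$. As $t\ge m$, the number $m'$ is large, and $t\ge g(m')$. This is a contradiction.

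So $Y_z$ computes $Z(m)$ for large $m$ by finding a witness at a stage $\ge g(m)$. This contradicts the minimality of $x$.

If an $n$-node has $(\Psi,z)$-guards for all $z<x$, call the largest of their arguments its \emph{bound}. It is \emph{confirmed} at stage $s$ if moreover $\Psi_s$ converges up to its bound on every path in $[T^s]$ through it. This depends only on its $\equiv_x$-class, and it is permanent once $s>\lambda_n$.

\emph{Step 2: for all large $n$, the $n$-node of $Y$ is eventually confirmed.} Let $\Xi$, on oracle $Y'$, output $Y'(m)$ once it finds a stage $s>m$ with the following property. For each $n$ whose nodes then have length at most $m$, the $n$-node of $Y'$ has all its guards, and $\Psi^{Y'}$ converges up to its bound. By Step 1, $\Xi^Y=Y$.

If the final $n$-node of $Y$ is never confirmed after stage $\lambda_n$, compactness gives $Y'\in P$ through it on which $\Psi$ does not converge up to the bound. Then $\Xi^{Y'}=Y\uh m$ for some $m\le\lambda_n$, and $m$ is large if $n$ is. Whenever $m\ge\lambda_{n'}$, the $n'$-restriction along $Y'$ is a window for $m$ at every late stage. If this happened for infinitely many $n$, then $Y$ would have windows for $\Xi$. So fix $n_0$ such that the $n$-node of $Y$ is eventually confirmed for all $n\ge n_0$.

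\emph{Step 3: if $n$-nodes $\rho\not\equiv_x\rho'$ are both eventually confirmed, their final strings eventually have incompatible $\Psi$-outputs.} Say the bound of $\rho$ is at most that of $\rho'$. Choose $i$ with $\rho(i)\not\equiv_x\rho'(i)$, and let $z=x\wedge d(\rho(i),\rho'(i))$. Let the $(\Psi,z)$-guard of $\rho$ have index $j\ge i+2$ and argument $m$.

At a late stage $s$, let $f(\gamma)$ and $f'(\gamma)$ be the values of $\Psi_s$ at $m$ on $T^s_s(\rho,\mu,\gamma,\mu')$ and $T^s_s(\rho',\mu,\gamma,\mu')$, for $\gamma\in A_j$. Here $\mu'$ is any fixed tuple, and $\mu$ is the tuple supplied by the guard, so that $f(p^z_j)\ne f(q^z_j)$. All these values are defined, by confirmation.

If the claim fails, then since (1) is impossible, $f(h(\rho(i)))=f'(h(\rho'(i)))$ for every homomorphism $h:A_i\to A_j$. Constant maps $h$ give $f=f'$. So $f$ is constant on links of $\rho(i),\rho'(i)$. It is also constant on $\equiv_x$-classes. By (d) and (e), $f(p^z_j)=f(q^z_j)$, a contradiction.

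\emph{Step 4: $Y_x\le_TZ$.} Let $\Xi$, on oracle $Y'$, output $\Psi^{Y'}(m)$ once it finds a stage $s>m$ at which the $n$-node of $Y'$ is confirmed, for every $n\ge n_0$ whose nodes then have length at most $m$. We can give $\Xi$ type $x$, and $\Xi^Y=Z$. Fix $n\ge n_0$. A path with more than $\lambda_n$ symbols of $\Xi$-output has an eventually confirmed $n$-node. So by Step 3, for large $m$ and $s$:
\begin{itemize}
\item[($*$)] if $Y'\in[T^s]$ and $\Xi^{Y'}\succeq Z\uh m$, then the $n$-nodes of $Y'$ and $Y$ are $\equiv_x$-equivalent.
\end{itemize}
Hence if $m$ is large and $|\Xi_s^Y|=m$, the $n$-restriction along $Y$ at stage $s$ is a window for $m$. Since $Y$ does not have windows for $\Xi$, there are a $Z$-computable $g$ and an $m_0$ with $|\Xi^Y_{g(m)}|>m$ for all $m\ge m_0$. The class
$$\{Y'\in P:\ \Xi^{Y'}_{g(m)}\succeq Z\uh m\text{ for all }m\ge m_0\}$$
is $\Pi^0_1(Z)$ and contains $Y$. By ($*$), all its members have $Y'_x=Y_x$. By compactness, $Y_x\le_TZ$.
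\end{proof}

We turn to the second construction, which defines the services. A separate copy is run for each functional $\Xi=\Psi_e$. It aims to produce $X$ meeting a list $Q_0,Q_1,\dots$ of all the following requirements.
\begin{itemize}
\item[(D)] For $\Psi$ of type $x$ and $y\not\le x$: $\Psi^X\ne X_y$.
\item[(M)] For $\Psi,\Psi'$ of incomparable types $x,y$: if $\Psi^X=\Psi'^X$ is total, it is computable from $X_{x\wedge y}$.
\item[(R)] For $\Psi$ of type $x\ne0$: if $\Psi^X$ is total, then $X_x\le_T\Psi^X$, or $\Psi^X\le_TX_z$ for some $z\not\ge x$.
\end{itemize}
Such an $X$ is good. Indeed, given $Z\le_TX$, take $x$ minimal with $Z\le_TX_x$. Then (M) rules out $Z\le_TX_z$ for $z\not\ge x$, so $Z\equiv_TX_x$ by (R).

Write $\sigma\preceq_x\tau$ if $\sigma_x\preceq\tau_x$. Two strings \emph{split} if their outputs under the functional in question are incompatible. The construction creates \emph{filters}. Each has an \emph{index} (the number of a requirement), a functional $\Psi$ of some type $x$, and a c.e.\ set of \emph{certified} strings. It is either a \emph{splitting} filter or a \emph{$z$-agreement} filter for some $z$. An agreement filter is \emph{live} until an event specified below. We shall maintain:
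\begin{itemize}
\item[(T)] two strings certified for a splitting filter are $\preceq_x$-comparable or split;
\item[(C)] two $\preceq_z$-comparable strings certified for a live $z$-agreement filter do not split.
\end{itemize}

A \emph{pool} for a list of filters $\Lambda=(F_1,\dots,F_k)$ is a chain $\Pi_0\supseteq\dots\supseteq\Pi_k\ne\emptyset$ of finite sets of strings, all of one length. A \emph{shape} is a subspace of a finite product of two-point subspaces of $\Theta$. A \emph{box} of shape $D$ is a pool with an isometric map $b:D\to\Pi_k$ and a homomorphism $r:\Pi_0\to D$ such that $r\circ b$ is the identity. We may pad a pool by appending the same letters to all its strings.

At each stage we have a finite rooted tree of \emph{vertices}. A vertex $\theta$ has a \emph{base} $\sigma_\theta$, a \emph{target list} of filters, and a box of extensions of $\sigma_\theta$. The box is for an initial part of the target list, called the \emph{current list}, which only grows. The target list of a child is an initial part of its parent's current list, possibly followed by a new filter.

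A vertex is either a \emph{fork} or \emph{done}. The root is a fork of level $e$. The children of a fork of level $n$ have level $n+1$, and the child of a done vertex has the same level as that vertex. A fork of level $n$ has a box whose shape $S_n$ is a set of \emph{slots} with pairwise agreement $0$. Its \emph{tips} are the strings in $b(S_n)$. A done vertex has one tip, a designated element of the range of $b$. Unless it is a leaf, a vertex has one child at each tip, with that tip as base.

A vertex will certify only extensions of its base, and only for filters in its resulting current list. A string that it certifies for an agreement filter will have output at least as long as its base. A pool is \emph{sound at $\theta$} if the following holds for each $F_h$ in its list, where $C$ is the set of strings certified for $F_h$ so far by $\theta$ and its past and present descendants.
\begin{itemize}
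\item[(S)] If $F_h$ is a splitting filter, $\sigma\in\Pi_h$ and $\tau\in\Pi_h\cup C$, then $\tau\preceq_x\sigma$ or $\tau,\sigma$ split.
\item[(A)] If $F_h$ is a live $z$-agreement filter and $\sigma\in\Pi_h$, then some $\tau\in C$ has $\tau\preceq_z\sigma$. Moreover there is $\sigma'\in\Pi_{h-1}$ with $\sigma'\equiv_z\sigma$ and $\Psi^{\sigma'}\succeq\Psi^\tau$ for all such $\tau$. We call $\sigma'$ a \emph{carrier} for $\sigma$.
\end{itemize}
Whenever a new pool is installed at $\theta$, all descendants of $\theta$ are deleted. The following operation brings a pool up to date with the work done above it since then.

Let $\Pi$ be a pool installed at $\theta$, and let $\theta$ have children $c_i$ at tips $\pi_i$. Let $Q^i$ be a pool for the current list of $c_i$, consisting of extensions of $\pi_i$, with all $Q^i$ of one length. Let $h_i$ be the length of the common initial part of the current lists of $\theta$ and $c_i$. Suppose $g$ is a homomorphism from $\Pi_0$ to strings, with $\pi_ig(\pi_i)\in Q^i_{h_i}$ for each $i$. The \emph{glued} pool has $h$-th set
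$$\{\sigma g(\sigma):\sigma\in\Pi_h\}\ \cup\bigcup_{i:\,h_i\ge h}Q^i_h.$$

\begin{lem}\label{lem:glue}
Assume {\rm(C)}. If $\Pi$ was sound at $\theta$ when installed and each $Q^i$ is sound at $c_i$, then the glued pool is sound at $\theta$.
\end{lem}

\begin{proof}
Fix $F_h$. The set $C$ consists of \emph{old} strings, certified by the time $\Pi$ was installed, and of sets $C_i$ certified by $c_i$ and its descendants. Members of $C_i$ extend $\pi_i$, and $C_i$ is empty if $h>h_i$.

For (S), two strings $\sigma g(\sigma)$ and $\sigma'g(\sigma')$ are equivalent or split, because $\sigma,\sigma'$ are and $g$ is a homomorphism. An old string is compared correctly with each new pool element, since that element extends a member of $\Pi_h$. Distinct tips split, which handles strings above different tips. It remains to compare $\sigma g(\sigma)$ with $Q^i_h\cup C_i$ when $h\le h_i$. If $\sigma\not\equiv_x\pi_i$, then $\sigma$ splits from $\pi_i$. Otherwise $\sigma g(\sigma)\equiv_x\pi_ig(\pi_i)\in Q^i_h$, and we use soundness of $Q^i$.

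For (A), the required $\tau$ exists by soundness of $\Pi$ and the $Q^i$. If $z=0$, then by (C) a carrier for the longest output on $C$ serves for every string. One is found in some $Q^i_{h-1}$, or by extending an old carrier. Now let $z\ne0$, and let $\xi$ lie in the $h$-th glued set. If $\tau\preceq_z\xi$ for some $\tau\in C_i$, then this $i$ is unique, and $\xi$ is $\equiv_z$-equivalent to a member of $Q^i_h$. The carrier of that member works. It also covers the old strings $\preceq_z\xi$, whose outputs are compatible with $\Psi^\tau$ and no longer. If there is no such $\tau$, then $\xi=\sigma g(\sigma)$, and $\sigma'g(\sigma')$ works for an old carrier $\sigma'$ of $\sigma$.
\end{proof}

Given a tip $\pi$ of a leaf at or above $\theta$, we define a \emph{flattening} at $\theta$ along $\pi$ recursively. At a leaf, take its pool. Otherwise take flattenings $Q^i$ at the children, along $\pi$ for the child below $\pi$ and along any leaf tips for the others. Pad them to one length, and write the chosen padded tips as $\pi_iu_i$. Then glue, with $g(\sigma)=u_i$ when $b(r(\sigma))=\pi_i$ if $\theta$ is a fork, and with $g$ constant if $\theta$ is done. This $g$ is a homomorphism, and the padded $\pi$ lies in the last set of the result.

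Gluing at a done vertex with tip $b(\alpha)$ gives a box of the same shape. Replace $b(\delta)$ by $b(\delta)g(b(\delta))$, let $r(\sigma g(\sigma))$ be the old $r(\sigma)$, and let $r=\alpha$ on the child's pool.

A done vertex $a$, with a box of shape $D$ for a list $\Lambda$ and with tip $b(\alpha)$, may be carrying out one of two kinds of \emph{step}.
\begin{itemize}
\item $\Conv(\alpha,\Psi)$. The vertex $a$ is \emph{ripe} if, for some leaf tip $\pi$ above it, $\Psi^\pi$ is at least as long as the strings in its pool. The \emph{result} is a flattening at $a$ along $\pi$.
\item $\Split(\alpha,\beta,\Psi,z)$. This is used only if any two $\equiv_z$-equivalent strings are the images of $\alpha,\beta$ under a homomorphism on $D$. The child $c$ of $a$ has target list $\Lambda F$, where $F$ is a new $z$-agreement filter for $\Psi$. The vertex $a$ is \emph{ripe} if the current list of $c$ begins with $\Lambda$ and some flattening $Q$ at $c$ has strings $b(\alpha)u\equiv_zb(\alpha)v$ in $Q_{|\Lambda|}$ that split. The filter $F$ is live until $a$ is first ripe. Choose a homomorphism $h$ with $h(\alpha)=u$ and $h(\beta)=v$. The \emph{result} is a pair of boxes, obtained by gluing $Q$ with $g=h\circ r$ and with $g$ constantly $v$.
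\end{itemize}
The two boxes resulting from $\Split(\alpha,\beta,\Psi,z)$ have the same $b(\beta)$, and the next step is always $\Conv(\beta,\Psi)$. The vertex carrying out that step stores both boxes, and uses the first for all other purposes. Once it is ripe, the output above $b(\beta)$ is incompatible with the output on one of the two versions of $b(\alpha)$. We form the result from that box. So after the two steps, $b(\alpha)$ and $b(\beta)$ split.

A \emph{plan} consists of a list $\Lambda$, a shape $D$, and a nonempty sequence of steps. Its \emph{$j$-th goal} is a box of shape $D$ for $\Lambda$ that has been through the first $j$ steps. Its $0$-th goal is written $\Bx(\Lambda,D)$. We use three kinds of plan.
\begin{itemize}
\item For (D), the shape is a pair $\alpha,\beta$ of agreement $x$, and the only step is $\Conv(\alpha,\Psi)$. Afterwards $b(\alpha)$ and $b(\beta)$ have the same output, which covers a place where they differ modulo $y$. \emph{Select} one of them, $\sigma$, with $\Psi^\sigma$ incompatible with $\sigma_y$.
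\item For (M), take $k$ two-point spaces of agreements $x,y,x,y,\dots$. The shape is the path $\delta_0,\dots,\delta_k$ in their product that changes one coordinate at a time, in order. By (d), for a suitable fixed $k$ we may use the steps $\Split(\delta_0,\delta_k,\Psi,x\wedge y)$ and $\Conv(\delta_k,\Psi)$. These are followed by $\Conv(\delta_i,\Psi)$ and $\Conv(\delta_i,\Psi')$ for every $i$. Afterwards the ends split, while neighbors agree on $\Psi$ or on $\Psi'$. So $\Psi$ and $\Psi'$ disagree on some $b(\delta_i)$, which we \emph{select}.
\item For a splitting filter $F$ with functional $\Psi$ of type $x$, and any shape $D$, begin with any $\Conv$ step for $\Psi$. For each pair $\alpha\not\equiv_x\beta$ in $D$, add $\Split(\alpha,\beta,\Psi,z)$ and $\Conv(\beta,\Psi)$. Here $z\not\ge x$ is the agreement of a two-point factor in which $\alpha,\beta$ differ modulo $x$, so a two-valued $h$ is always available. Afterwards any two strings of $b(D)$ are $\equiv_x$-equivalent or split. The goal $\Bx(\Lambda F,D)$ is pursued as the last goal of this plan.
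\end{itemize}
The goal $\Bx(\Lambda F,D)$ has the index of $F$. The goals $j\ge1$ of a plan have the index of its requirement or filter, as does any agreement filter created by one of its steps.

Some vertices have a goal as their \emph{task}. A new vertex with task $\Bx(\emptyset,D)$ is done at once, with pool $\{\sigma_\theta\delta:\delta\in D\}$. Any other new vertex of level $n$ is a fork with empty current list and pool $\{\sigma_\theta\delta:\delta\in S_n\}$. New pools are padded so that leaf tips at stage $s$ have length at least $s$.

A fork with current list $\Lambda$ \emph{seeks} $\Bx(\Lambda F,S_n)$ if $F$ is next on its target list. When its list is complete, it seeks its task if it has one, and otherwise it is \emph{idle}. On achieving its task it becomes done. Its tip is then the one named by its step, or the selected string for (D) and (M), or else any string of $b(D)$.

If $\theta$ seeks $G$, an \emph{attempt for $\theta$} is a descendant of one of the following kinds. Its index is that of $G$, and $\theta$ is its \emph{caller}.
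\begin{itemize}
\item If $G$ is the $j$-th goal of a plan with list $\Lambda$, where $j\ge1$, the attempt has target list $\Lambda$ and the $(j-1)$-st goal as its task. When done, it carries out step $j$.
\item If $G=\Bx(\Lambda F,D)$ for an agreement filter $F$ with functional $\Psi$, the attempt $a$ has target list $\Lambda$. Call a string \emph{long enough} if its $\Psi$-output is at least as long as the tips of $\theta$. If $\sigma_a$ is long enough, then $a$ has task $\Bx(\Lambda,D)$ and is ripe as soon as it is done. Its result is any flattening at $a$. Otherwise $a$ is a \emph{waiting} attempt, has no task, and is never ripe.
\end{itemize}
An attempt is \emph{spent} at a vertex $\xi$ if it has ever been ripe, or if it is waiting and $\sigma_\xi$ is long enough.

Each vertex also has a \emph{number} and a \emph{stack} of attempts. The root has number $0$, an empty stack, an empty target list and no task. An attempt of index $i$ has number $i+1$. At the end of each stage, every leaf $\xi$ receives children by the first rule that applies.
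\begin{enumerate}
\item[(i)] If $\xi$ is done, its child has no task and inherits its number, stack and list. A new agreement filter is added to the list if $\xi$ is carrying out a $\Split$ step.
\item[(ii)] Suppose some attempt $a$ on the stack of $\xi$ is spent at $\xi$, and the current list of $\xi$ begins with the target list of $a$. Take the first such $a$. Each child is a new attempt for the caller of $a$. Its stack is the part of the stack before $a$, followed by itself.
\item[(iii)] If $\xi$ seeks a goal, each child is an attempt for $\xi$ and adds itself to the stack.
\item[(iv)] If $\xi$ is idle with number $i$, each child has number $i+1$ and inherits the stack and list. If $Q_i$ is of kind (R), the child adds a new splitting filter of index $i$ to its target list. Otherwise its task is the last goal of the plan for $Q_i$.
\end{enumerate}
The filters in a target list have increasing indices, all below the number of the vertex. The target list of an attempt consists of those filters in its caller's target list whose index is below that of the attempt.

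Let $a$ be a ripe attempt for $\theta$, with list $\Lambda$. To let $\theta$ \emph{adopt} $a$, treat $a$ as a leaf holding its result, with some $\pi\in b(D)$ as its tip. Flatten at $\theta$ along $\pi$, and keep the sets $\Pi_0,\dots,\Pi_{|\Lambda|}$. If the result is a pair of boxes, do this for both, with $\pi=b(\beta)$. If $\theta$ was seeking $\Bx(\Lambda F,D)$, add $b(D)$ as a last set. In that case also certify for $F$ all of $b(D)$ if $F$ is a splitting filter, and $\sigma_a$ if it is an agreement filter. Install this box at $\theta$, which thereby achieves the goal it was seeking. All new tips of $\theta$ extend $\sigma_a$.

This is indeed a box. All vertices between $\theta$ and $a$ have current lists beginning with $\Lambda$, so $b(D)\subseteq\Pi_{|\Lambda|}$. Extend $r$ by giving the value $r(\pi)$ to all strings not coming from the result. Each such string either has agreement $0$ with $\sigma_a$ on the first $|\sigma_a|$ places, or coincides with $\pi$ from there on. So $r$ is still a homomorphism.

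\begin{lem}\label{lem:sound}
Every pool is sound when installed, every flattening is sound, and {\rm(T)} and {\rm(C)} always hold.
\end{lem}

\begin{proof}
We use induction on stages. By Lemma \ref{lem:glue}, we need only check the new certifications and the new last set when $\theta$ adopts $a$ for a goal $\Bx(\Lambda F,D)$. Let $\pi$ be the tip of $\theta$ below $a$, and let $\phi$ be the vertex that introduced $F$. The children of $\theta$ are attempts for $\theta$, so they and their descendants have certified nothing for $F$.

Consider a string $\tau$ previously certified for $F$. Let $\xi$ be the last vertex on the branch from $\phi$ to $\theta$ such that $\tau$ was certified by $\xi$ or a past or present descendant. Then $F$ is in the current list of $\xi$. Either $\tau$ is old for the pool of $\xi$, or $\tau$ extends a tip of $\xi$ that is off the branch.

If $F$ is a splitting filter, soundness of that pool shows in both cases that $\tau\preceq_x\pi$ or $\tau,\pi$ split. The strings of $b(D)$ extend $\pi$ and are pairwise equivalent or split. This gives (T) and (S).

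Let $F$ be a live $z$-agreement filter, and suppose $\tau$ is $\preceq_z$-comparable with $\sigma_a$. If $z\ne0$, the first case holds and $\tau\preceq_z\sigma_a$. Before the adoption, flatten at $\phi$ along a tip above $a$, and let $\sigma$ be the padded tip. For any $z$ we have $\tau\preceq_z\sigma$. By (A), $\sigma$ has a carrier $\sigma'$ in the set numbered $|\Lambda|$. If $\tau$ and $\sigma_a$ split, so would $\sigma'$ and $\sigma$. The parent of $\phi$ would then be ripe, and $F$ would not be live. This gives (C). Finally, each string of $b(D)$ extends $\sigma_a$, which is long enough, so it is its own carrier.
\end{proof}

It remains to say when adoptions take place. For each $n>e$, keep a list of \emph{conflicts}. Whenever two $n$-nodes have incompatible outputs $\Xi_s^{\rho[s]}$ and $\Xi_s^{\rho'[s]}$ for the first time since the last action of a level below $n$, add this pair of outputs to the list. The list has at most $M_n=|N_{k_n}|^2(a_{n-1}+1)$ entries.

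Let $S_{n-1}$ be the product of $M_n$ two-point spaces of agreement $0$. The $i$-th coordinate of a slot \emph{forbids} one member of the $i$-th conflict, once that conflict is listed. A string is \emph{consistent} with a tip if it extends no string forbidden so far by the slots chosen on the way to that tip. It is consistent with a vertex if it is consistent with its base. A string extends at most one member of each conflict. So if it is consistent with a vertex, it is consistent with some leaf tip above that vertex.

A \emph{service} to a vertex $\theta$ of level $n$ is possible at stage $s$ if there are:
\begin{itemize}
\item a ripe attempt $a$ for $\theta$;
\item a string $\eta$ consistent with $a$, with $|\eta|\le|\sigma_a|$;
\item an $n$-restriction $R$ such that every $\Xi_s^{R(\rho)}$ consistent with $\theta$ is an initial segment of $\eta$.
\end{itemize}
This is decidable, since $\eta$ may be taken to be empty or one of these outputs. The service performs $R$ and lets $\theta$ adopt $a$. Adoptions occur only in this way. In particular, other actions on $T$ do not disturb the vertices.

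The child of a done vertex has no task. So a vertex of level $n$ has at most $2n$ ancestors, hence a target list of length at most $2n$, and it is served at most $2n+1$ times. The number of vertices of level $n$ ever created is therefore bounded in terms of $S_e,\dots,S_{n-1}$. Only the copies with $e<n$ have services of level $n$. So $a_0,\dots,a_{n-1}$ determine a bound $b_n$, and then $a_n$. This completes the definition of both constructions.

Now suppose $Y\in P$ has windows for $\Xi$, and let $Z=\Xi^Y$. Let $\cX$ be the class of all $X\in\Theta^\omega$ such that, at every stage $s$, the string $X\uh|\Xi_s^Y|$ is an initial segment of a leaf tip consistent with $\Xi_s^Y$. This is a $Y$-computably bounded $\Pi^0_1(Y)$ class.

\begin{lem}\label{lem:path}
The class $\cX$ is nonempty. For $X\in\cX$, the vertices that are never deleted and have bases below $X$ form an infinite path. For each $\theta$ on this path, only finitely many attempts for $\theta$ on the path are ever ripe.
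\end{lem}

\begin{proof}
Let $\pi'$ be a leaf tip consistent with $\Xi^Y_{s+1}$ at stage $s+1$. We find a leaf tip consistent with $\Xi^Y_s$ at stage $s$ that agrees with $\pi'$ on the first $|\Xi_s^Y|$ places. If $\pi'$ is not above a vertex served at stage $s$, take the old leaf tip that it extends. Otherwise let the service use $\theta,a,\eta,R$. Then $\Xi^Y_s$ is consistent with $\theta$, and it is one of the $\Xi_s^{R(\rho)}$ because $Y\in P$. So $\Xi^Y_s\preceq\eta$, and hence it is consistent with $a$. Take a consistent leaf tip above $a$. Both it and $\pi'$ extend $\sigma_a$, and $|\sigma_a|\ge|\eta|$. Iterating backwards shows that any finitely many of the conditions defining $\cX$ can be met. By compactness $\cX\ne\emptyset$.

Let $X\in\cX$. If $\theta$ is never deleted and $\sigma_\theta\prec X$, then after its last service its tips and children are permanent, and $X$ extends exactly one tip. This gives the path. The definition of $\cX$ shows that every initial segment of $Z$ is always consistent with every vertex on the path.

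Suppose $\theta$, of level $n$, has infinitely many attempts on the path that are ripe at some stage. Choose $s_0\geq k_{n+1}$ after which no level $\le n$ acts and no conflict of level $n$ is listed. Let $g(m)$ be the first stage after $s_0$ at which some attempt $a$ for $\theta$ is ripe, is consistent with $Z\uh m$, and has $|\sigma_a|\ge m$. Then $g$ is total and $Z$-computable. So for some $m$ there is an $n$-window $R$ for $m$ at a stage $s\ge t=g(m)$. Say $\Xi_s^{R(\rho^*)}=Z\uh m$.

If $\Xi_s^{R(\rho)}$ is compatible with $Z\uh m$, it is an initial segment of $Z\uh m$. Suppose it is incompatible. Since action (1) is impossible at stage $s$, the nodes $\rho$ and $\rho^*$ already give a conflict, listed by stage $s_0$. The member coming from $\rho^*$ is an initial segment of $Z$. So the slot of level $n-1$ below $\theta$ forbids the other member, and $\Xi_t^{R(\rho)}$ is inconsistent with $\theta$. Hence the truncation of $R$ to stage $t$, with $\eta=Z\uh m$, makes a service to $\theta$ possible at stage $t$. This contradicts the choice of $s_0$.
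\end{proof}

\begin{lem}\label{lem:good}
Every $X\in\cX$ is good.
\end{lem}

\begin{proof}
All vertices in this proof lie on the path of $X$ and are taken in their final states. We start with an observation. Suppose $F$ is in the target list of $\mu$. Suppose also that no attempt after $\mu$ has a caller before $\mu$, or an index at most that of $F$. Then every vertex from $\mu$ on has $F$ in its current list. Otherwise the first exception would be followed by an attempt whose list omits $F$.

In this situation $X$ extends arbitrarily long strings certified for $F$. If $F$ is a splitting filter and $\Psi^X$ is total, (T) shows that every certified $\tau$ with $\Psi^\tau\prec\Psi^X$ has $\tau_x\prec X_x$. So $X_x\le_T\Psi^X$. If $F$ is a $z$-agreement filter that stays live, these initial segments of $X$ have arbitrarily long outputs. By (C), every certified $\tau$ with $\tau_z\prec X_z$ has $\Psi^\tau\prec\Psi^X$. So $\Psi^X\le_TX_z$.

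We show by induction that for each $i$ there is an idle vertex $\nu_i$ with number $i$, such that every later attempt has index at least $i$ and a caller after $\nu_i$. Along the way we show that $Q_i$ is met. Let $\nu_0$ be the root. Given $\nu_i$, let $\Lambda$ be its list and $\mu$ its child. By the observation, all later current lists begin with $\Lambda$. Rule (iv) created $\mu$.

Suppose first that no attempt of index $i$ follows $\nu_i$. If $Q_i$ is of kind (R), the observation applies to the new filter of $\mu$, so $Q_i$ is met. Take $\nu_{i+1}=\mu$. Otherwise $\mu$ is done, $X$ extends its selected string, and $Q_i$ is met. Take $\nu_{i+1}$ to be the child of $\mu$.

Otherwise let $\theta$ be the caller of the first attempt of index $i$ after $\nu_i$. No later attempt has a caller before $\theta$. For (D) and (M) this holds because $\theta=\mu$. For (R), rule (ii) cannot apply to a caller between $\nu_i$ and $\theta$: its attempts have the filter of $\mu$ in their lists, and the vertices after $\theta$ do not.

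The attempts for $\theta$ have list $\Lambda$. So by rule (ii), each one that is ever ripe is followed by another. By Lemma \ref{lem:path} there is a last one, $a$, and it is never ripe. Then no attempt after $a$ has a caller before $a$. If $a$ is not done, its child is an attempt for $a$, necessarily of index $i$. So $a$ seeks an earlier goal of the same plan, and we repeat the argument with $a$ in place of $\theta$.

After finitely many repetitions we reach an attempt $a$ of index $i$ that is done and never ripe, such that no later attempt has a caller before it. Let $c$ be its child. If the step of $a$ is a $\Conv$ step, its functional is partial on $X$, so $Q_i$ is met. No later list contains a filter of index $i$, and we take $\nu_{i+1}=c$.

If the step is $\Split(\alpha,\beta,\Psi,z)$, the agreement filter $F$ of $c$ stays live. If no attempt of index $i$ follows $c$, the observation gives $\Psi^X\le_TX_z$. This meets $Q_i$ by the choice of $z$ in the plan, and we take $\nu_{i+1}=c$.

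In the remaining case, let $\theta'$ be the caller of the first attempt of index $i$ after $c$. It seeks a goal $\Bx(\Lambda F,D)$. As before, no later attempt has a caller before $\theta'$. An attempt for $\theta'$ whose base is long enough has a task of index below $i$, or an immediate one. So it becomes done and ripe, and is followed by another such attempt. By Lemma \ref{lem:path} there are none. Hence the first attempt for $\theta'$ is waiting and is never spent on the path. Thus $\Psi^X$ is partial and $Q_i$ is met. Take this attempt as $\nu_{i+1}$.
\end{proof}

\begin{thm}\label{thm:main}
For every Scott set $\cS$ and every finite lattice $L$, there is $X\in\cS$ such that the Turing degrees below $X$ form a lattice isomorphic to $L$. In particular, every PA degree bounds an initial segment isomorphic to $L$.
\end{thm}

\begin{proof}
We may assume that $L$ has more than one element, and we identify sequences with their codes as sets. Choose $Y\in P\cap\cS$. If $Y$ has windows for no functional, it is good by Lemma \ref{lem:nowindows}. Otherwise $\cS$ contains a member of the class $\cX$, by Lemma \ref{lem:path}, and that member is good by Lemma \ref{lem:good}. For the last statement, every PA degree computes all members of some Scott set.
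\end{proof}

To apply this we use the extension theorem for $\cD$ \cite[Theorem II.4.11]{lerman}. Let $H$ be a finite upper semilattice with least element, contained in a finite partial order $M$. Suppose that no element of $M\setminus H$ lies below an element of $H$, and that joins in $H$ remain joins in $M$. The theorem says that every upper semilattice embedding of $H$ into $\cD$ preserving the least element extends to an order embedding of $M$, provided that this element is also least in $M$.

\begin{cor}\label{cor:main}
For every Scott set $\cS$, the structures $\cDS$ and $\cD$ satisfy the same $\forall\exists$ sentences in the language of partial orders. In particular, the $\forall\exists$ theory of $\cDS$ is decidable.
\end{cor}

\begin{proof}
By \cite{westrick}, every $\forall\exists$ sentence true in $\cD$ is true in $\cDS$. Conversely, suppose $\cD\models\forall\bar y\,\varphi(\bar a,\bar y)$, with $\varphi$ quantifier-free. The joins of subsets of $\bar a$, including $\mathbf 0$, form a finite lattice $L$. By Theorem \ref{thm:main}, $\cDS$ has an initial segment $H$ isomorphic to $L$. Let $\bar b\in H$ correspond to $\bar a$. For any $\bar c\in\cDS$, the extension theorem extends the isomorphism $H\to L$ to an order embedding of $H\cup\bar c$ into $\cD$. So $\varphi(\bar b,\bar c)$ holds. Thus every $\exists\forall$ sentence true in $\cD$ is true in $\cDS$.
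\end{proof}

Westrick's half of Corollary \ref{cor:main} holds in every $\omega$-model of $\mathsf{WWKL}$, but the other half does not. Almost every real bounds no minimal degree \cite{paris}, and the columns of a Martin-L\"of random real with this property generate such a model.

We have not determined which $\forall\exists$ sentences in the language with join hold in every Scott set.

\end{document}
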